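\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}

\title{Asymptotics for the cycle lengths of a word in random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Words in independent random permutations describe how closed curves lift to random covers of graphs and surfaces. Their short cycles have been understood since the work of Nica, whereas results on long cycles have required words of a special form. We prove that the normalized cycle lengths of every nontrivial word which is not a proper power converge to the Poisson--Dirichlet law with parameter one. Words that are not conjugate, up to inversion, have independent limits. For words that involve two letters in an essential way, the permutations may have any conjugation invariant laws with a sublinear number of cycles. In the uniform case we also obtain the moments of the cycle counts up to lengths of linear order, and deduce the Goncharov and Erd\H{o}s--Tur\'an limit theorems for words. The limit law is first shown to be a tilting of the Poisson--Dirichlet law, and the tilting is then determined from a martingale of likelihood ratios.
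\end{abstract}

\section{Introduction}

Let $F$ be the free group on a finite set $A$, and let $\sigma=(\sigma_a)_{a\in A}$ be independent uniform permutations of $[N]=\{1,\ldots,N\}$. Substituting them into a word $w\in F$ gives a random permutation $w(\sigma)$. If $F$ is the fundamental group of a graph or of a punctured surface, then $\sigma$ defines a random cover with $N$ sheets, and the cycles of $w(\sigma)$ are the components of the preimage of the closed curve $w$. One would like to know how many components there are and how long they are.

For a permutation $\pi$ of $n$ points, let $K(\pi)$ be its number of cycles. Let $p(\pi)$ be the nonincreasing sequence of its cycle lengths divided by $n$, completed with zeros. When $w$ is a single letter the answers are classical. Kingman \cite{Kin} and Vershik and Shmidt \cite{VS} proved that
\begin{equation}\label{pd}
p(w(\sigma))\stackrel{\mathrm d}{\longrightarrow}\PD(1),
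\end{equation}
the Poisson--Dirichlet law with parameter one. Goncharov \cite{Gon} and Erd\H{o}s and Tur\'an \cite{ET} proved, respectively, that
\begin{equation}\label{clt}
\frac{K(w(\sigma))-\log N}{(\log N)^{1/2}}\stackrel{\mathrm d}{\longrightarrow}\mathcal N(0,1),
\qquad
\frac{\log\operatorname{ord}w(\sigma)-\frac12\log^2N}{(\frac13\log^3N)^{1/2}}\stackrel{\mathrm d}{\longrightarrow}\mathcal N(0,1),
\end{equation}
where $\operatorname{ord}$ denotes the order of a permutation.

The literature on general words is mostly concerned with short cycles. Nica \cite{Nica} showed that if $w\ne1$ is not a proper power, then the number of cycles of a fixed length $t$ is asymptotically Poisson with mean $1/t$, as for a single letter. The corrections in powers of $1/N$ are studied in \cite{LP,PP,HP}, and conjugation invariant permutations are treated in \cite{KM}. Cycles of bounded length, however, contain a vanishing fraction of the points. Information on long cycles is available for particular words. Commutators \cite{GS} and products of two nontrivial words in disjoint letters \cite{LST} are almost uniformly distributed when evaluated in the alternating group. The limit \eqref{pd} is also known for certain products of two conjugation invariant permutations that arise from random surfaces \cite{Gam,CP,BCP}. To our knowledge, it has remained open whether the universality found by Nica extends to \eqref{pd} and \eqref{clt}.

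We prove that it does: \eqref{pd} and \eqref{clt} hold for every $w\neq1$ that is not a proper power, and \eqref{pd} fails for every other word. We also determine the joint limit for several words, allow nonuniform permutations in \eqref{pd}, and estimate the cycle counts uniformly for lengths up to a constant times $N$.

One step of our proof uses a device from species sampling. Favaro, Lijoi and Pr\"unster \cite{FLP}, building on \cite[Theorem 3.8]{Pit}, find the limit law of the number of new species under a prior that is a tilting of a tractable reference model. They use the fact that the likelihood ratios of a growing sample form a martingale under the reference model, whose limit is the tilting function. Here the cycles play the role of species and $\PD(1)$ is the reference. We show that any limit law of $p(w(\sigma))$ is a bounded tilting of $\PD(1)$, and then compute the martingale, which turns out to be constant. In contrast with \cite{FLP}, absolute continuity is not given in advance, and most of the work goes into proving it. It follows from an entropy inequality, which reduces the problem to the split--merge chain studied in \cite{DMZZ}.

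Section 2 sets up the notation and recalls the facts on split--merge transformations that we need. The results are stated and proved in Section 3, and Section 4 comments on their scope.

\section{Words and split--merge transformations}

Permutations act on the right of $[N]$, and we write $xa$ for $x\sigma_a$. Conjugate words have the same cycle lengths, so all words are taken to be cyclically reduced. A family $w_1,\ldots,w_m$ of such words is \emph{admissible} if no $w_i$ is trivial or a proper power, and $w_i$ is not conjugate to $w_h^{\pm1}$ for $h\ne i$.

Let $\ell_i$ be the length of $w_i$, let $J_i$ be a copy of $\mathbb Z/\ell_i\mathbb Z$, and let $J$ be the disjoint union of the $J_i$. We call its elements \emph{positions}. Write $s_j$ for the letter read from position $j$ to position $j+1$, so that $w_i=s_0\cdots s_{\ell_i-1}$ on $J_i$. Define a permutation of $[N]\times J$ by
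\begin{equation}\label{T}
T(x,j)=(xs_j,\,j+1).
\end{equation}
The cycles of its restriction $T_i$ to $[N]\times J_i$ correspond to those of $w_i(\sigma)$ and are $\ell_i$ times as long. Thus $p(T_i)=p(w_i(\sigma))$ and $K(T_i)=K(w_i(\sigma))$.

For $a\in A$ set $E_a=\{j:s_j=a^{\pm1}\}$. For $j\in E_a$ put $(j^-,j^+)=(j,j+1)$ if $s_j=a$, and $(j^-,j^+)=(j+1,j)$ if $s_j=a^{-1}$. Then $T$ maps one of the points $(x,j^-)$ and $(xa,j^+)$ to the other. Since the words are cyclically reduced, both $j\mapsto j^-$ and $j\mapsto j^+$ are injective on $E_a$.

Let $w^{(j)}=s_js_{j+1}\cdots s_{j-1}$ be the rotation starting at $j$. The rotations of an admissible family are distinct, and
\begin{equation}\label{conj}
w^{(j^+)}=a^{-1}w^{(j^-)}a,\qquad j\in E_a.
\end{equation}
It is classical that $F$ has a total order invariant under left and right multiplication. Order each $J_i$ by comparing rotations in this order, and put $J_1\prec\cdots\prec J_m$. By \eqref{conj},
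\begin{equation}\label{stack}
i^-\prec j^-\iff i^+\prec j^+,\qquad i,j\in E_a.
\end{equation}
Such an order is a \emph{stacking} in the sense of Louder and Wilton \cite{LW}; see also Helfer and Wise \cite{HW}.

We turn to the limiting objects. Let $\nabla$ be the compact space of sequences $p_1\ge p_2\ge\cdots\ge0$ with $|p|:=\sum p_i\le1$, under coordinatewise convergence. As $p_i\le1/i$, this convergence is uniform, and $\|p\|^2:=\sum p_i^2$ is continuous. The \emph{split--merge kernel} $Q$ on $\nabla$ merges the parts $i<h$ with probability $2p_ip_h$, splits part $i$ uniformly with probability $p_i^2$, and does nothing with probability $1-|p|^2$. The parts are then ranked again. We use the following theorem of Diaconis, Mayer-Wolf, Zeitouni and Zerner \cite{DMZZ}, reproved in \cite{Sch}:
\begin{equation}\label{unique}
\PD(1)\text{ is the only $Q$-invariant probability measure on }\{|p|=1\}.
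\end{equation}
Recall also that $\int\|p\|^2\,\dd\PD(1)=1/2$.

To relate $Q$ to permutations, list the $n$ points of a permutation cycle by cycle, longest cycles first, going round each cycle in its own order. The \emph{location} of a point is its rank in the list divided by $n$.

\begin{lemma}\label{cut}
For each $k\ge0$ there are measurable functions $\Psi$ and $\Delta$ on $\nabla\times[0,1]^{2k}$ with the following properties.
\begin{enumerate}
\item[(i)] Let $\pi_n$ be permutations of sets of diverging size with $p(\pi_n)\to p$. Let $\pi'_n$ be $\pi_n$ followed by transpositions $(z_1\,z_2),\ldots,(z_{2k-1}\,z_{2k})$, which depend on $n$. Suppose the locations of the $z_h$ converge to distinct numbers $u_h$, none equal to $p_1+\cdots+p_i$ for $0\le i\le\infty$. Then $p(\pi_n')\to\Psi(p,u)$ and $K(\pi_n')-K(\pi_n)\to\Delta(p,u)$.
\item[(ii)] If $U$ is uniform on $[0,1]^{2k}$, then $\Psi(p,U)$ has law $Q^k(p,\cdot)$ and
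\[
\E\,\Delta(p,U)=\sum_{h=0}^{k-1}\int(2\|p'\|^2-1)\,Q^h(p,\dd p').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $u_h<|p|$, then $z_h$ eventually lies in a cycle of fixed rank. If $u_h>|p|$, its cycle has vanishing relative length and eventually contains no other marked point. Hence the permutation induced on the marked points is eventually constant, and the relative lengths of the arcs between consecutive marked points converge. These data depend only on $(p,u)$. The cycles of $\pi'_n$ that meet marked points are unions of these arcs, in a pattern fixed by the induced permutation, and the other cycles are unchanged. This defines $\Psi$ and $\Delta$ and proves (i).

For $k=1$, (ii) is immediate from this description. So the transition law of $p(\pi_n)$ under one transposition with independent uniform endpoints converges to $Q(p,\cdot)$ whenever $p(\pi_n)\to p$. By induction, the law after $h$ such transpositions converges to $Q^h(p,\cdot)$. Applied to $\pi$, one such transposition changes $K$ by $2\|p(\pi)\|^2-1+o(1)$ on average. Now (ii) follows by applying (i) to independent uniform points.
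\end{proof}

\section{Asymptotics of the cycle lengths of $w(\sigma)$}

Changing one $\sigma_a$ at two points $x,y$ cuts and rejoins the cycles of $T$ at several pairs $(x,j),(y,j)$ at once. The points $(x,j)$, $j\in J$, are all determined by $x$. We shall see that their locations are nevertheless asymptotically independent.

\subsection{Asymptotic distribution of the long cycles}

\begin{theorem}\label{main}
Let $w_1,\ldots,w_m$ be admissible. For each $N$, let $\sigma_a$, $a\in A$, be independent random permutations of $[N]$. Assume one of the following:
\begin{enumerate}
\item[(a)] each $\sigma_a$ is uniform;
\item[(b)] each $\sigma_a$ has a conjugation invariant law with $K(\sigma_a)/N\to0$ in probability, and each $w_i$ involves at least two elements of $A$.
\end{enumerate}
Then, as $N\to\infty$,
\[
\bigl(p(w_1(\sigma)),\ldots,p(w_m(\sigma))\bigr)\stackrel{\mathrm d}{\longrightarrow}\PD(1)^{\otimes m}.
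\]
\end{theorem}

The proof needs three preliminary results. The first concerns the Shannon entropy $H$. Comparing vertex and edge terms along a stacking is an idea from \cite{LW}, and related inequalities for polymatroids are due to Shomroni \cite{Sho}. What we need is the case of equality.

\begin{lemma}\label{entropy}
Let $X=(X_j)_{j\in J}$ take finitely many values. Suppose that, for every $a$, the vectors $(X_{j^-})_{j\in E_a}$ and $(X_{j^+})_{j\in E_a}$ have the same law, and let $H_a$ be its entropy. Then $H(X)\le\sum_aH_a$. If equality holds, the $X_j$ are independent.
\end{lemma}

\begin{proof}
Set $v_j=H(X_j\mid X_i:i\prec j)$ and, for $j\in E_a$,
\[
e_j=H(X_{j^-}\mid X_{i^-}:i\in E_a,\ i^-\prec j^-).
\]
By the hypothesis and \eqref{stack}, $e_j$ is unchanged if all minus signs are replaced by plus signs. Conditioning reduces entropy, so $e_j\ge\max(v_j,v_{j+1})$. The chain rule gives $H(X)=\sum_jv_j\le\sum_je_j=\sum_aH_a$.

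Suppose equality holds. Then $v_j=e_j=v_{j+1}$ for all $j$. We proceed by induction on $h$, assuming that the coordinates indexed by $I=J_1\cup\cdots\cup J_{h-1}$ are independent. We first show that each $X_j$, $j\in J_h$, is independent of $X_I$.

Fix $a$ and $j\in E_a\cap J_h$. As $e_j=v_{j^-}$, adding $X_I$ to the conditioning in $e_j$ does not change its value. Summing over these $j$ shows that $(X_{j^-})_{j\in E_a\cap J_h}$ is conditionally independent of $X_I$ given $(X_{i^-})_{i\in E_a\cap I}$. The same is true with plus signs.

The conditional law of $X_j$ given $X_I$ is a function on the support of $X_I$, which is a product set. Let $I_j\subset I$ be the set of coordinates on which this function depends. By the preceding paragraph and the hypothesis, for $j\in E_a\cap J_h$ there is a set $B\subset E_a\cap I$ with
\[
I_{j^-}=\{i^-:i\in B\},\qquad I_{j^+}=\{i^+:i\in B\}.
\]
By \eqref{conj}, the sets $R_j=\{w^{(i)}:i\in I_j\}$ therefore satisfy $R_{j+1}=s_j^{-1}R_js_j$. Going once round $J_h$, conjugation by $w^{(j)}$ permutes the finite set $R_j$. So if $i\in I_j$, then $w^{(i)}$ commutes with a positive power of $w^{(j)}$. The centralizer of that power in $F$ is generated by $w^{(j)}$, and $w^{(i)}$ is not a proper power. Hence $w^{(i)}=(w^{(j)})^{\pm1}$, contrary to admissibility. Thus $I_j$ is empty, and $X_j$ is independent of $X_I$.

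In particular, $v_j=H(X_j)$ for the least element $j$ of $J_h$. Both $v_j$ and the law of $X_j$ are constant on $J_h$, so $v_j=H(X_j)$ throughout $J_h$. Each of these $X_j$ is therefore independent of the vector of its predecessors, which completes the induction.
\end{proof}

A \emph{colouring} is a map $c:[N]\times J\to[q]$. Its \emph{defect} is the number of points $\omega$ with $c(T\omega)\ne c(\omega)$. Its \emph{type} is the law of $(c(x,j))_{j\in J}$ for $x$ uniform in $[N]$. The next proof uses the first moment count that underlies Bowen's $f$-invariant \cite{Bow}, followed by a change of measure.

\begin{proposition}\label{colour}
Assume (b). For every $q$ and $\varepsilon>0$ there is $\delta>0$ such that, with probability tending to one, the type of every colouring with defect at most $\delta N$ is within total variation distance $\varepsilon$ of the product of its marginals.
\end{proposition}

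\begin{proof}
We first let the $\sigma_a$ be uniform and consider defects up to $2\delta N$. For a law $\nu$ on $[q]^J$, write $\nu_a^\pm$ for the law of the coordinates $(j^\pm)_{j\in E_a}$. Call $\nu$ \emph{bad} if its distance from the product of its marginals is at least $\varepsilon$, while $\nu_a^-$ and $\nu_a^+$ are within distance $2\delta$ for every $a$. By Lemma \ref{entropy} and compactness, there is $\gamma>0$ such that, for all small $\delta$, every bad $\nu$ satisfies
\[
H(\nu)-\sum_aH(\nu_a^+)\le-\gamma.
\]

Fix a colouring $c$ of type $\nu$ and put $c_a^\pm(x)=(c(x,j^\pm))_{j\in E_a}$. If its defect is at most $2\delta N$, then for each $a$ we have $c_a^+(xa)=c_a^-(x)$ for all but $2\delta N$ values of $x$. In particular $\nu_a^-$ and $\nu_a^+$ are within distance $2\delta$.

The sequences $(c_a^+(xa))_{x\in[N]}$ are independent for different $a$. Each is uniform among the rearrangements of $(c_a^+(x))_{x\in[N]}$, of which there are $\exp\{NH(\nu_a^+)+O(\log N)\}$. The number of sequences within Hamming distance $2\delta N$ of a given one is at most $e^{\eta N}$, where $\eta\to0$ as $\delta\to0$. There are at most $e^{NH(\nu)}$ colourings of type $\nu$, and polynomially many types. So the expected number of colourings with bad type and defect at most $2\delta N$ is at most
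\[
\exp\{(|A|\eta-\gamma)N+O(\log N)\}\le e^{-\gamma N/2}
\]
for $\delta$ small and $N$ large.

Now assume (b). Choose a uniform point in each cycle of $\sigma_a$, and multiply $\sigma_a$ by a uniform cyclic permutation of the chosen points. The result $\tilde\sigma_a$ is an $N$-cycle that differs from $\sigma_a$ at no more than $K(\sigma_a)$ points. Its law is conjugation invariant, hence uniform on $N$-cycles. If this is done independently for each $a$, the likelihood ratio of $\tilde\sigma$ with respect to uniform permutations is at most $N^{|A|}$. The exceptional event above therefore has probability at most $N^{|A|}e^{-\gamma N/2}$ for $\tilde\sigma$. Finally, passing from $\sigma$ to $\tilde\sigma$ changes every defect by at most $|J|\max_aK(\sigma_a)$, which is less than $\delta N$ with probability tending to one.
\end{proof}

The dynamics that we obtain will be an even power of $Q$, so \eqref{unique} will only show that a limit law is a tilting of $\PD(1)$. Parity is a real issue, since a commutator, for instance, takes only even values. The martingale of likelihood ratios shows that it leaves no trace in the limit.

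\begin{proposition}\label{mart}
If $\nu$ is a probability measure with a bounded density with respect to $\PD(1)$ and $\nu Q^2=\nu$, then $\nu=\PD(1)$. Moreover, $Q^{2n}f\to\int f\,\dd\PD(1)$ in $L^2(\PD(1))$ for every bounded measurable $f$.
\end{proposition}

\begin{proof}
We use the description of $Q$ by virtual permutations \cite{KOV,Tsi}. Let $p$ have law $\PD(1)$. Take disjoint oriented circles of lengths $p_i$, and sample independent uniform points $\xi_1,\xi_2,\ldots$ from their union. Let $\pi_n\in S_n$ send $i$ to the index of the point among $\xi_1,\ldots,\xi_n$ that follows $\xi_i$ on its circle. Then $\pi_n$ is uniform, it is obtained from $\pi_{n+1}$ by deleting $n+1$ from its cycle, and $p=\lim p(\pi_n)$ almost surely; see \cite[Chapter 3]{Pit}. Write $\pi=(\pi_n)$ and $p=p(\pi)$.

If $\rho\in S_n$, multiplication by $\rho$ commutes with deleting indices larger than $n$. Hence $(\pi_h\rho)_{h\ge n}$ determines a sequence $\pi\rho$ with the same law as $\pi$. If $\rho$ is a product of $k$ disjoint transpositions, $p(\pi\rho)$ is obtained by cutting and rejoining the circles at $2k$ independent uniform points. By Lemma \ref{cut}, its conditional law given $p$ is $Q^k(p,\cdot)$. Taking $k=1$ shows that $Q$ is a self-adjoint contraction of $L^2(\PD(1))$.

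Let $g=\dd\nu/\dd\PD(1)$, so that $Q^2g=g$. The likelihood ratio of the law of $\pi_n$ under $\nu$ to its law under $\PD(1)$ is the martingale
\[
M_n(\pi_n)=\E[g(p)\mid\pi_n].
\]
If $\rho$ is a product of two disjoint transpositions, then
\[
\E\bigl[\{g(p(\pi\rho))-g(p(\pi))\}^2\bigr]=2\langle g,g-Q^2g\rangle=0.
\]
Consequently $M_n(\pi_n\rho)=M_n(\pi_n)$ for all such $\rho\in S_n$. For $n\ge5$ they generate the alternating group, so
\[
M_n=1+b_n\operatorname{sgn}\pi_n,\qquad |b_n|\le1.
\]
Given $\pi_n$, the point $n+1$ is fixed by $\pi_{n+1}$ with probability $1/(n+1)$, and otherwise the sign changes. The martingale property thus reads $b_n=-\frac{n-1}{n+1}b_{n+1}$. So $|b_n|/(n(n-1))$ does not depend on $n\geq 5$, and $|b_n|\le1$ forces it to vanish. By martingale convergence, $g=\lim M_n=1$.

For the second assertion we may take $f\ge0$. By the spectral theorem, $Q^{2n}f$ converges in $L^2$ to a bounded function $g\ge0$ with $Q^2g=g$ and the same integral as $f$. By the first assertion, $g$ is constant.
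\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Case (a) reduces to (b) by replacing every letter $a$ with a product $a'a''$ of two new letters, which carry independent uniform permutations. The new words are cyclically reduced. They are admissible, because the homomorphism $a'\mapsto a$, $a''\mapsto1$ recovers the old ones. So assume (b), and pass to a subsequence along which $(p(T_i))_{i\le m}$ converges in law to some $\mu$ on $\nabla^m$, with marginals $\mu_i$.

\emph{Independence of locations.} List the points of each $T_i$ as in Section 2, starting every cycle at position $0$. Let $\varphi(x,j)$ be the location of $(x,j)$. For fixed $j$, the values $\varphi(x,j)$ form a grid of mesh $1/N$. The colouring $c=\lceil q\varphi\rceil$ has defect at most $2qm$. Indeed, in each list the colour changes fewer than $q$ times, and fewer than $q$ cycles have more than one colour.

Let $X,Y$ be independent uniform elements of $[N]$, independent of $\sigma$. Proposition \ref{colour}, applied for every $q$, shows that the conditional law of $(\varphi(X,j))_{j\in J}$ given $\sigma$ converges weakly, in probability, to Lebesgue measure on $[0,1]^J$. Therefore
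\begin{equation}\label{joint}
\bigl((p(T_i))_{i\le m},\,\varphi(X,\cdot),\,\varphi(Y,\cdot)\bigr)\stackrel{\mathrm d}{\longrightarrow}\mu\otimes\mathrm{Leb}\otimes\mathrm{Leb}.
\end{equation}

\emph{Invariance.} Fix $a$, let $\tau=(X\,Y)$, and replace $\sigma_a$ by $\tau\sigma_a\tau$. This preserves the law of $\sigma$. With $\epsilon_j=\mathbf 1\{j\in E_a\}$, the permutation \eqref{T} becomes $T'(x,j)=(x\tau^{\epsilon_j}s_j\tau^{\epsilon_j},j+1)$. Conjugating $T'$ by the involution $(x,j)\mapsto(x\tau^{\epsilon_j},j)$ gives
\[
(x,j)\longmapsto(xs_j\tau^{\epsilon_j+\epsilon_{j+1}},\,j+1).
\]
This is $T$ followed by the transpositions of $(X,j)$ and $(Y,j)$, for all $j$ with $\epsilon_{j-1}\ne\epsilon_j$. Let $k_{i,a}$ be the number of such $j$ in $J_i$. It is even. It is positive for some $a$, because $w_i$ involves two elements of $A$.

The difference $K(T_i')-K(T_i)$ is bounded by $k_{i,a}$ in absolute value and has mean zero. Hence \eqref{joint}, Skorokhod's representation and Lemma \ref{cut} show that
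\begin{equation}\label{inv}
\mu\text{ is invariant under }Q^{k_{1,a}}\otimes\cdots\otimes Q^{k_{m,a}},
\end{equation}
and that, for each $i$,
\begin{equation}\label{drift}
\sum_{h=0}^{k_{i,a}-1}\int(2\|p\|^2-1)\,\dd(\mu_iQ^h)=0.
\end{equation}

\emph{Absolute continuity.} Fix $i$, and choose $a$ with $k=k_{i,a}>0$. The law $\bar\mu=k^{-1}\sum_{h<k}\mu_iQ^h$ is $Q$-invariant, and $\int\|p\|^2\,\dd\bar\mu=1/2$ by \eqref{drift}. The kernel $Q$ preserves $|p|$, and with probability $|p|^2$ it performs one split--merge step on $p/|p|$. It follows that the image of the finite measure $|p|^2\bar\mu(\dd p)$ under $p\mapsto p/|p|$ is $Q$-invariant. By \eqref{unique} it is a multiple of $\PD(1)$, whence
\[
\frac12=\int\|p\|^2\,\dd\bar\mu=\frac12\int|p|^2\,\dd\bar\mu.
\]
So $|p|=1$ almost surely and $\bar\mu=\PD(1)$. In particular $\mu_i$ has a density, bounded by $k$, with respect to $\PD(1)$.

\emph{Identification.} Put $k_i=\sum_ak_{i,a}$, which is positive and even. Composing the kernels in \eqref{inv} gives, for bounded measurable $f_1,\ldots,f_m$ and every $n$,
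\[
\int f_1\otimes\cdots\otimes f_m\,\dd\mu=\int Q^{nk_1}f_1\otimes\cdots\otimes Q^{nk_m}f_m\,\dd\mu.
\]
By Proposition \ref{mart} and the bound on the density, $Q^{nk_i}f_i\to\int f_i\,\dd\PD(1)$ in $L^2(\mu_i)$. These functions are uniformly bounded, so the right side tends to $\prod_i\int f_i\,\dd\PD(1)$. Thus $\mu=\PD(1)^{\otimes m}$, and the theorem follows by compactness of $\nabla^m$.
\end{proof}

\subsection{Cycles of intermediate length}

From now on the $\sigma_a$ are uniform, and $w\ne1$ is a single word, of length $\ell$, that is not a proper power. Let $C_{t_1,\ldots,t_m}$ be the number of ordered $m$-tuples of distinct cycles of $w(\sigma)$ with lengths $t_1,\ldots,t_m$. The next result covers the whole range between Nica's theorem and Theorem \ref{main}.

\begin{theorem}\label{meso}
For every $m\ge1$ there are constants $c,C>0$, depending only on $w$ and $m$, such that
\[
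\bigl|t_1\cdots t_m\,\E\,C_{t_1,\ldots,t_m}-1\bigr|\le\frac{Ct}{N}
\qquad\text{whenever } t:=t_1+\cdots+t_m\le cN.
\]
\end{theorem}

Consider the graph on $[N]$ with an edge labelled $a$ from $x$ to $xa$, for every $x$ and $a$. A point $\omega=(x,j)$ lies \emph{above} the vertex $x$, and it traverses an edge $e(\omega)$ on its way to $T\omega$. For a subgraph $\Gamma$, let $\chi(\Gamma)$ be its number of edges minus its number of vertices. Then $\sum_x(\deg_\Gamma x-2)=2\chi(\Gamma)$, with loops counted twice.

\begin{lemma}\label{overlap}
Let $P$ be a disjoint union of cycles of $T$ and at most one path of consecutive distinct points, and let $\Gamma$ be the graph that $P$ traverses. Call a vertex \emph{special} if its degree in $\Gamma$ is at least three or if it is an end of the path. The number of points of $P$ that share their edge with another point of $P$ is at most $\ell^2$ times the number of special vertices.
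\end{lemma}

\begin{proof}
Suppose that $\omega=(x,j)$ and $\omega'\ne\omega$ belong to $P$ and share an edge. Follow $\omega$ forwards. Follow $\omega'$ forwards or backwards, so that it crosses the common edge in the same direction. The first walk reads $w^{(j)}$. The second reads another rotation of $w$ or the inverse of a rotation. These words differ, because $w$ is not a proper power and no nontrivial element of $F$ is conjugate to its inverse. So the walks separate after $h$ steps, with $1\le h<\ell$. Either one of them has reached an end of the path by then, or the vertex where they separate has degree at least three in $\Gamma$. In both cases one of $T\omega,\ldots,T^{\ell-1}\omega$ lies above a special vertex. There are $\ell$ points above each vertex, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{meso}]
Throughout, $c$ is small and $C$ may change from line to line. By symmetry assume that $t_m$ is the largest length, and put $L=\ell t_m\ge t/m$. Let $\omega_1,\ldots,\omega_m$ be independent uniform points of $[N]\times J$, independent of $\sigma$. Let $B$ be the event that they lie on distinct cycles of $T$ with lengths $\ell t_1,\ldots,\ell t_m$. Then
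\[
t_1\cdots t_m\,\E\,C_{t_1,\ldots,t_m}=N^m\P(B).
\]
On $B$, write $\chi\ge0$ for the value of $\chi(\cdot)$ on the graph traversed by the $m$ cycles. Define $B'$ and $\chi'$ in the same way from the first $m-1$ points. For $m=1$, $B'$ is the sure event and $\chi'=0$.

We reveal $\sigma$ along the walks, as in Broder and Shamir \cite{BS}. A \emph{trial} consists of choosing a starting point or following an edge not yet revealed. It is a \emph{coincidence} if it lands on a vertex already visited. Among the first $n\le N/2$ trials, each has conditional probability at most $2n/N$ of being a coincidence. A walk with $\kappa$ coincidences increases $\chi(\cdot)$ of the revealed graph by $\kappa-1$.

\emph{Opening the longest cycle.} Let $B^*\subset B$ be the event that no other point of the $m$ cycles shares the edge of $T^{L-1}\omega_m$. Given $\sigma$ and the cycles, $\omega_m$ is uniform on its cycle. There are at most $2\chi$ special vertices, so Lemma \ref{overlap} gives, on $B$,
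\begin{equation}\label{simple}
\P(B\setminus B^*\mid\sigma,\text{ the $m$ cycles})\le2\ell^2\chi/L.
\end{equation}

Reveal the first $m-1$ walks and then the first $L-1$ steps from $\omega_m$. Let $\kappa$ count the coincidences of this last walk. Its conditional mean, given the earlier walks, is at most $Ct^2/N$. Let $D$ be the event that $B'$ holds and neither $e(T^{L-1}\omega_m)$ nor $e(T^{-1}\omega_m)$ has been revealed. This event is determined by what has been revealed, and
\[
B^*=D\cap\{T^L\omega_m=\omega_m\}.
\]
Indeed, if the walk closes with a new edge, its cycle has length exactly $L$ and differs from the earlier ones. On $D$, the conditional probability of closing is $1/(N-u)$, where $u\le\ell t$ is the number of revealed edges with the relevant label. On $B^*$ we have $\chi=\chi'+\kappa$. Consequently
\begin{equation}\label{open}
N\P(B^*)=\P(D)\bigl(1+O(t/N)\bigr),\qquad
\E[\chi;B^*]\le\frac2N\Bigl(\E[\chi';B']+\frac{Ct^2}N\P(B')\Bigr).
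\end{equation}

\emph{Upper bounds.} Let $h=\lfloor L/(4\ell^2)\rfloor+1$. On $B\cap\{\chi\ge h\}$ there are at least $m+h$ coincidences among at most $n=\ell t+m$ trials. Moreover $\chi\le n\le Rh$ for a constant $R=R(\ell,m)$. Choose $c$ so that $2n/N\le2^{-R-1}$. Then
\begin{equation}\label{tail}
\E[\chi;B,\chi\ge h]\le n2^n\Bigl(\frac{2n}N\Bigr)^{m+h}
\le\frac{(2Rh)^{m+2}\,2^{R+1-h}}{N^{m+1}}\le\frac C{N^{m+1}}.
\end{equation}
The same bound holds for $\P(B,\chi\ge h)$. If $\chi<h$, the right side of \eqref{simple} is at most $1/2$. Hence $\P(B,\chi<h)\le2\P(B^*)$ and $\E[\chi;B,\chi<h]\le2\E[\chi;B^*]$. Induction on $m$, using \eqref{open} and \eqref{tail}, now gives
\begin{equation}\label{upper}
\P(B)\le CN^{-m},\qquad\E[\chi;B]\le Ct^2N^{-m-1}.
\end{equation}
Inserting the second bound in \eqref{simple}, we get
\begin{equation}\label{star}
\P(B\setminus B^*)\le CtN^{-m-1}.
\end{equation}

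\emph{The closing edge is usually new.} We claim that
\begin{equation}\label{new}
\P(B'\setminus D)\le CtN^{-m}.
\end{equation}
Given $\sigma,\omega_1,\ldots,\omega_{m-1}$, every point $T^i\omega_m$ is uniform. So its edge is traversed by one of the first $m-1$ cycles with conditional probability at most $\ell t/N$. Call $\omega$ \emph{repeated} if $e(T^i\omega)=e(\omega)$ for some $0<|i|<L$. The only other way for $D$ to fail on $B'$ is that $T^{L-1}\omega_m$ or $T^{-1}\omega_m$ is repeated. By \eqref{upper} and uniformity, it suffices to show that $\P(B',\,\omega_m\text{ is repeated})\le CtN^{-m}$.

Suppose first that the cycle of $\omega_m$ is shorter than $3L$. It is then one of the first $m-1$ cycles, or a further cycle of length $\ell t'$ with $t'<3t_m$. By \eqref{upper}, after decreasing $c$, these cases contribute at most $CtN^{-m}$.

Otherwise, consider the path of $3L$ points starting at $\omega_m$. Reveal it after the first $m-1$ cycles, and let $\kappa'$ be its number of coincidences. If $\kappa'=0$, none of its middle $L$ points is repeated. If $\kappa'\ge1$, the union of the path and the cycles has at most two vertices of degree one. It therefore has at most $2(\chi'+\kappa')+2\le4(\chi'+\kappa')$ special vertices. By Lemma \ref{overlap}, at most $4\ell^2(\chi'+\kappa')$ of the middle points are repeated. Each middle point is uniform, so this case contributes at most
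\[
\frac{4\ell^2}L\,\E[\chi'+\kappa';B']\le\frac{Ct^2N^{-m}}L\le CtN^{-m}.
\]
This proves \eqref{new}.

Together, \eqref{open}, \eqref{star} and \eqref{new} yield $N^m\P(B)=N^{m-1}\P(B')+O(t/N)$. The theorem follows by induction on $m$.
\end{proof}

\begin{remark}
The limit \eqref{pd} fails for $w^d$ whenever $d\ge2$. For small $\varepsilon$, Theorem \ref{meso} bounds from below the expected number of cycles of $w(\sigma)$ whose length lies in $[\varepsilon N,2\varepsilon N]$ and is divisible by $d$. There are at most $1/\varepsilon$ such cycles, so one exists with probability bounded away from zero. It breaks into $d$ equal cycles of $w^d(\sigma)$. But the set $\{p:p_i=p_{i+1}\ge\varepsilon/d\text{ for some }i\}$ is closed and has $\PD(1)$ measure zero. Hence a nontrivial word satisfies \eqref{pd} if and only if it is not a proper power.
\end{remark}

\subsection{Number of cycles and order}

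\begin{corollary}
If $w\ne1$ is not a proper power and the $\sigma_a$ are uniform, then $\E K(w(\sigma))=\log N+O(1)$ and both limits in \eqref{clt} hold.
\end{corollary}

\begin{proof}
Theorem \ref{meso} gives $\E C_t=1/t+O(1/N)$ for $t\le cN$, and at most $1/c$ cycles are longer. This proves the first assertion.

Put $\lambda=\log N$ and $b=\lfloor Ne^{-\lambda^{1/4}}\rfloor$. The expected number of cycles longer than $b$ is $O(\lambda^{1/4})$. Each contributes one to $K$ and at most $\lambda$ to the logarithm of the order, so they are negligible in \eqref{clt}.

Let $f_t=1$ or $f_t=\lambda^{-1}\log t$. Set $S=\sum_{t\le b}f_tC_t$ and $\tilde S=\sum_{t\le b}f_tZ_t$, where the $Z_t$ are independent Poisson variables with means $1/t$. Expanding $S^m$ into sums over tuples of distinct cycles and applying Theorem \ref{meso}, we obtain
\[
\E S^m=\bigl(1+O(b/N)\bigr)\E\tilde S^m
\]
for each fixed $m$. Here $\E\tilde S^m=O(\lambda^m)$, and $b/N$ decays faster than any power of $\lambda$. Thus the moments of $S-\E\tilde S$ and $\tilde S-\E\tilde S$ differ by $o(1)$.

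The cumulants of $\tilde S$ are $\sum_{t\le b}f_t^m/t=O(\lambda)$. For the two choices of $f$, its mean is $\lambda$ or $\lambda/2$ up to $O(\lambda^{1/4})$, and its variance is asymptotic to $\lambda$ or $\lambda/3$. The method of moments gives the first limit in \eqref{clt}. It also gives the second, with the order replaced by the product of the cycle lengths not exceeding $b$.

It remains to compare this product with the least common multiple, which we do as in \cite{DP}. Let $D_d$ count the cycles whose length is at most $b$ and divisible by $d$. The logarithm of the ratio is at most $\sum_{d\ge2}(D_d-1)_+\log d$. Theorem \ref{meso} for $m=1,2$ gives
\[
\E(D_d-1)_+\le\min\{\E D_d,\ \E D_d(D_d-1)\}\le C\min\{\lambda/d,\ \lambda^2/d^2\}.
\]
So the expected logarithm of the ratio is $O(\lambda\log^2\lambda)=o(\lambda^{3/2})$, as required.
\end{proof}

\section{Concluding remarks}

In geometric terms, Theorem \ref{main} applies to a uniform random cover of a finite connected graph, or of a hyperbolic surface with a finitely generated free fundamental group. The preimage of a primitive closed geodesic divides into components whose relative lengths are asymptotically $\PD(1)$, whether or not the geodesic is simple. Distinct unoriented primitive geodesics behave independently.

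Theorem \ref{main} is a weak limit theorem and gives no rate. In particular it does not determine the probability that $w(\sigma)$ is a single cycle, where parity does matter. We have also not treated generators with a linear number of cycles, such as the involutions in \cite{Gam}. Some restriction is needed there, since a positive density of fixed points in every generator produces a positive density of fixed points in $w(\sigma)$. Covers of closed surfaces would require a further idea, because conjugating a single generator does not preserve the surface relation.

\end{document}
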